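# Baumslag–Solitar relations in groups of birational transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the relations that hold in every birational action of a Baumslag–Solitar group, in all dimensions and characteristics. In particular $BS(m,n)$ embeds in some Cremona group if and only if it is residually finite, so $BS(2,3)$ embeds in none. More generally, in a finitely generated group of birational transformations, a commensurated finitely generated abelian subgroup is virtually contained in an abelian normal subgroup. We also show that every birational action of the Baumslag–Gersten group has cyclic image.

**Contents.** 1. Introduction. 2. Preliminary reductions. 3. Proofs of the main theorems. 4. Further remarks.

## 1 Introduction

A *variety* is an integral separated scheme of finite type over a field. We place no restriction on the field or the dimension. A *birational action* of a group $\Gamma$ is a homomorphism $\Gamma\to\operatorname{Bir}(X)$ for some variety $X$. For nonzero integers $m,n$ let
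$$BS(m,n)=\langle a,t\mid ta^mt^{-1}=a^n\rangle .$$
This group is residually finite exactly when $|m|=1$, $|n|=1$ or $|m|=|n|$ [Meskin72]. We decide whether the remaining groups have faithful birational actions.

They have no faithful regular actions, since finitely generated groups of automorphisms of a variety are residually finite [Bass-Lubotzky83]. The closest earlier result is due to Blanc and Déserti, who showed that they do not embed in $\operatorname{Bir}(\mathbb P^2_{\mathbb C})$ [Blanc-Déserti15, Corollary 6.4]. Their proof uses the classification of plane birational maps by degree growth. To our knowledge the question has remained open in every dimension at least three.

The general restrictions known in higher dimension do not decide it. Residual finiteness is known for subgroups of $\operatorname{Bir}(X)$ with property (T) in characteristic zero [Cantat-Xie18], and for finitely generated subgroups with property FW [Cornulier21], [Lonjou-Urech21]. But $BS(m,n)$ maps onto $\mathbb Z$ and has neither property. Cornulier proved that finitely generated subgroups of Cremona groups have solvable word problem and polynomial sofic profile [Cornulier13]. The group $BS(m,n)$ passes both tests: he showed that its sofic profile is at most linear.

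**Theorem 1.** *Let $d=\gcd(m,n)$, and let $J\subset BS(m,n)$ be the normal closure of the commutators $[t^ka^dt^{-k},a]$, $k\in\mathbb Z$.*

*(i) The subgroup $J$ acts trivially in every birational action of $BS(m,n)$.*

*(ii) There is a birational action on $\mathbb P^2_{\mathbb C}$ whose kernel is exactly $J$.*

*(iii) The group $BS(m,n)$ embeds in $\operatorname{Bir}(X)$ for some variety $X$ if and only if $|m|=1$, $|n|=1$ or $|m|=|n|$.*

By [Moldavanskii10], $J$ is the intersection of the finite index subgroups of $BS(m,n)$. So birational actions detect exactly the elements that finite quotients detect.

A subgroup $A\subset\Gamma$ is *commensurated* if $A\cap gAg^{-1}$ has finite index in $A$ for every $g\in\Gamma$. An example is $\langle a\rangle\subset BS(m,n)$. The obstruction behind Theorem 1 applies to such subgroups of any rank.

**Theorem 2.** *Let $\Gamma\subset\operatorname{Bir}(X)$ be finitely generated, and let $A\subset\Gamma$ be a commensurated finitely generated abelian subgroup. Then $\Gamma$ has an abelian normal subgroup $N$ which commutes with $A$ and contains a finite index subgroup of $A$.*

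For residually finite $\Gamma$ this conclusion follows from [Caprace et al.20]. Our proof uses no finite quotients of $\Gamma$. As a consequence, a generalized Baumslag–Solitar group of any rank has a faithful birational action if and only if it is linear (Corollary 3.2). This excludes the non-linear CAT(0) groups of [Leary-Minasyan21], in which the commensurated subgroup is undistorted.

The same method applies to the Baumslag–Gersten group
$$BG=\langle a,b,t\mid b=tat^{-1},\ bab^{-1}=a^2\rangle .$$

**Theorem 3.** *The element $a$ acts trivially in every birational action of $BG$.*

Cantat and Cornulier ask whether a Cremona group can contain an element of infinite order with more than doubly exponential distortion [Cantat-Cornulier20]. The group $BG$ is the classical source of such elements. Theorem 3 rules out this source, but it does not answer their question.

The proofs have two steps. We first make an abelian subgroup act regularly on a scheme of finite type over $\mathbb Z$. The induction on codimension used for this comes from [Cornulier21] and [Lonjou-Urech21], and the latter paper includes a regularization statement for distorted elements. Related arguments for polycyclic groups appear in [Golota26]. We do not use these results. Our additional point is that the whole commensurator acts on the obstruction once the non-dense orbits are discarded.

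After the first step, each point over a finite field is fixed by a finite index subgroup of the abelian group. The second step studies these stabilizers at typical points. Counting such points to approximate a birational action is the method of [Cornulier13] and [Cantat-Xie18]. We combine it with quantitative forms of the contraction argument of [Mautner57] and the least prime argument of [Higman51].

Section 2 sets up the two steps, Section 3 proves the theorems, and Section 4 records a further consequence and some open questions.

## 2 Preliminary reductions

### 2.1 Arithmetic models

A field is called *finitely generated* if it is finitely generated over its prime field.

**Lemma 2.1.** *If a finitely generated group $\Gamma$ acts birationally on a variety, then it acts on a finitely generated field with the same kernel.*

**Proof.** Let $X$ be the variety and $k$ its ground field. The group acts by $k$-automorphisms on $k(X)=k(x_1,\dots,x_r)$. For $s$ in a finite symmetric generating set, write each $s(x_j)$ as a rational expression in $x_1,\dots,x_r$. Let $k_0\subset k$ be the field generated by the coefficients. Then $k_0(x_1,\dots,x_r)$ is $\Gamma$-invariant. An element acting trivially on it fixes $k$ and all the $x_j$, so it acts trivially on $k(X)$. $\square$

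From now on $K$ is a finitely generated field. Let $\mathfrak X$ be the set of local subrings $R_{\mathfrak p}\subset K$, where $R$ is a finitely generated ring with fraction field $K$ and $\mathfrak p$ is a prime of $R$. Each $\operatorname{Spec}R$ injects into $\mathfrak X$.

If $R_{\mathfrak p}=R'_{\mathfrak p'}$, then clearing denominators gives $R[1/f]=R'[1/f']$ for some $f\in R\setminus\mathfrak p$ and $f'\in R'\setminus\mathfrak p'$. So the $\operatorname{Spec}R$ glue to a scheme structure on $\mathfrak X$. This scheme is irreducible and in general not separated. The group $\operatorname{Aut}(K)$ acts on it by $\mathcal O\mapsto g(\mathcal O)$. It is an arithmetic version of the globalization in [Cornulier21].

A *model* is a nonempty quasi-compact open subset of $\mathfrak X$. It is of finite type over $\mathbb Z$, hence noetherian. Finite unions, finite intersections and nonempty open subsets of models are models.

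The *codimension* of a point $\mathcal O\in\mathfrak X$ is $\dim\mathcal O$. It is preserved by $\operatorname{Aut}(K)$ and increases strictly under proper specialization. It is at most $e+1$, where $e$ is the transcendence degree of $K$ over its prime field.

For a finite field $F$, the set $\mathfrak X(F)$ consists of pairs $(\mathcal O,\varphi)$, where $\varphi:\mathcal O\to F$ is a local homomorphism. The group $\operatorname{Aut}(K)$ acts on it by $g(\mathcal O,\varphi)=(g\mathcal O,\varphi\circ g^{-1})$. For $Z\subset\mathfrak X$ let $Z(F)$ be the set of pairs with $\mathcal O\in Z$. If $Y$ is a model, then $Y(F)$ is finite.

**Lemma 2.2.** *Let $Y$ be a model. There are finite fields $F_1,F_2,\dots$ such that the sets $P_i=Y(F_i)$ are nonempty and the following hold as $i\to\infty$, with $h_i=1+\lceil\log_2|P_i|\rceil$.*

*(a) For every $g\in\operatorname{Aut}(K)$ we have $h_i^2\,|P_i\setminus gP_i|=o(|P_i|)$.*

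*(b) Every $g\ne1$ in $\operatorname{Aut}(K)$ fixes only $o(|P_i|)$ points of $P_i$.*

**Proof.** We first arrange that
$$h_i^2\,|Z(F_i)|=o(|P_i|)\qquad\text{for every proper closed } Z\subset Y. \tag{2.1}$$
There are countably many such $Z$, and a finite union of them is again proper. By a diagonal argument it suffices to treat one $Z$.

Choose a prime $p$ such that the fiber $Y_p$ has dimension $e$, and $Z_p$ is empty or has dimension less than $e$. If $K$ has positive characteristic, take $p$ to be that characteristic. Otherwise any large $p$ works. Choose a power $q$ of $p$ such that $Y_p\otimes\mathbb F_q$ has a geometrically irreducible component of dimension $e$.

By [Lang-Weil54], a scheme of finite type and dimension $j$ over $\mathbb F_q$ has $O(Q^j)$ points over $\mathbb F_Q$, as $Q$ runs through the powers of $q$. It has $(1+o(1))Q^j$ points if it is geometrically irreducible. So $|Y(\mathbb F_Q)|\asymp Q^e$ and $|Z(\mathbb F_Q)|=O(Q^{e-1})$. This proves (2.1).

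For (a), apply (2.1) to $Z=Y\setminus gY$.

For (b), choose $u\in K$ with $g^{-1}u\ne u$. Let $R$ be a finitely generated ring with fraction field $K$ which contains $u$, $g^{-1}u$ and $(u-g^{-1}u)^{-1}$. At a point of $(\operatorname{Spec}R)(F_i)$ we have $\varphi(u)\neq\varphi(g^{-1}u)$, so $g$ does not fix it. Apply (2.1) to $Z=Y\setminus\operatorname{Spec}R$. $\square$

We will also use the following inequality, valid for a finite subset $P$ of a set on which $g$ acts:
$$|P\setminus g^{-j}P|\le j\,|P\setminus gP|\qquad(j\ge0). \tag{2.2}$$

### 2.2 Invariant models for commensurated subgroups

Let $\Gamma$ act on $K$, not necessarily faithfully. Let $A\cong\mathbb Z^r$ be a commensurated subgroup, written additively, and put $V=A\otimes\mathbb Q$. For $g\in\Gamma$ let
$$L(g)=A\cap g^{-1}Ag .$$
Conjugation by $g$ maps $L(g)$ into $A$ and extends uniquely to $\Delta(g)\in GL(V)$. This defines a representation $\Delta$ of $\Gamma$.

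For a subgroup $B\subset\Gamma$, call a model $Y$ *$c$-stable under $B$* if its set of points of codimension less than $c$ is $B$-invariant. Every model is $1$-stable, and an $(e+2)$-stable model is invariant. Below, density always means density in $\mathfrak X$.

**Lemma 2.3.** *Let $Y$ and $Y'$ be $c$-stable under $B$.*

*(a) For $g\in B$, the symmetric difference $Y\triangle gY$ has finitely many points of codimension $c$.*

*(b) The set $Y\triangle Y'$ has only finitely many points of codimension $c$ with dense $B$-orbit.*

**Proof.** The set $Y\setminus Y'$ is closed in $Y$. Let $z$ be a point of it of codimension $c$. Either $z$ is one of its finitely many generic points, or $z$ is a specialization of some $w\in Y\setminus Y'$ of codimension less than $c$.

If $Y'=gY$, there is no such $w$. In general, stability gives $Bw\subset\mathfrak X\setminus Y'$. This set is closed, so it contains $Bz$, and $Bz$ is not dense. Exchanging $Y$ and $Y'$ completes the proof of both parts. $\square$

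We recall a standard fact about ends. Let $D$ be a finitely generated abelian group. Let $S\subset D$ be infinite with infinite complement, and suppose that $S\triangle(S+v)$ is finite for all $v\in D$. Then $D$ has more than one end, so it has rank one. Moreover $S$ differs by a finite set from $\chi^{-1}(\mathbb N)$ for some surjection $\chi:D\to\mathbb Z$. In particular,
$$\text{$S$ and $D\setminus S$ meet each coset of each finite index subgroup in an infinite set.} \tag{2.3}$$

**Proposition 2.4.** *Suppose that $A$ preserves no model. Then there is a nonempty finite $\Delta(\Gamma)$-invariant set $\mathcal W$ of hyperplanes of $V$ with the following property: if $W\in\mathcal W$ and $\Delta(g)W=W$, then $\Delta(g)$ acts on $V/W$ by $\pm1$.*

**Proof.** Let $c\geq1$ be the largest integer for which some model $Y$ is $c$-stable under $A$. Call an $A$-orbit of codimension $c$ points *broken* if it meets both $Y$ and its complement.

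Each broken orbit meets $Y\triangle vY$ for some $v$ in a fixed basis of $A$. By Lemma 2.3(a) there are finitely many broken orbits. By the maximality of $c$ there is at least one. Choose the $c$-stable model $Y$ so that their number is least.

*Step 1. Every broken orbit $o$ is dense, and $o\cap Y$ and $o\setminus Y$ are both infinite.* If this fails, one of the following operations applies.

- If $o$ is not dense, remove the $A$-invariant closed set $\overline o$ from $Y$.
- If $o\cap Y$ is finite, remove the closures of its points from $Y$. No other point of codimension at most $c$ is affected.
- If $o$ is infinite and $o\setminus Y$ is finite, choose $v\in A$ that moves $o\setminus Y$ off itself. This is possible because $o$ is a torsor under an infinite quotient of $A$. Replace $Y$ by $Y\cup vY$, which contains $o$.

Each operation gives a $c$-stable model for which $o$ is not broken and no new orbit is broken. This contradicts the choice of $Y$.

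*Step 2. The union $E$ of the broken orbits is $\Gamma$-invariant.* Let $B\subset\Gamma$ be finitely generated abelian, and let $Y'$ be $c$-stable under $B$. Define $E(B,Y')$ to be the set of points $z$ of codimension $c$ such that $Bz$ is dense and both $Bz\cap Y'$ and $Bz\setminus Y'$ are infinite. By Step 1, $E=E(A,Y)$.

By Lemma 2.3(b), the set $E(B,Y')$ does not depend on $Y'$. It is also unchanged when $B$ is replaced by a finite index subgroup $B'$. Indeed, $Bz$ is a finite union of translates of $B'z$ and $\mathfrak X$ is irreducible, so one orbit is dense exactly when the other is. The infiniteness conditions agree by Lemma 2.3(a) and (2.3).

For $g\in\Gamma$ put $B=A\cap gAg^{-1}$. Then
$$gE=E(gAg^{-1},gY)=E(B,gY)=E(B,Y)=E .$$

*Step 3. The hyperplanes.* For $z\in E$, the fact about ends shows that the stabilizer of $z$ in $A$ spans a hyperplane $W_z\subset V$. This hyperplane is constant on $A$-orbits, and $W_{gz}=\Delta(g)W_z$. So $\mathcal W=\{W_z:z\in E\}$ is nonempty, finite and invariant.

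Suppose that $\Delta(g)$ preserves $W\in\mathcal W$ and acts on $V/W$ by $\theta$. Then $g$ permutes $E_W=\{z\in E:W_z=W\}$, which is a finite union of $A$-orbits. A finite index subgroup of $A\cap W$ fixes $E_W$ pointwise.

Take $B=jA$, with $j$ sufficiently divisible. Then $B\subset L(g)$. Put $B'=gBg^{-1}=\Delta(g)B$. We may also assume that $B\cap W$ and $B'\cap W$ fix $E_W$ pointwise. Let $B''=B\cap B'$.

The images $\overline B,\overline{B'},\overline{B''}$ in $V/W\cong\mathbb Q$ are infinite cyclic, and each acts freely on $E_W$ with finitely many orbits. Counting the $B''$-orbits in two ways gives
$$[\overline B:\overline{B''}]\cdot|E_W/B|=[\overline{B'}:\overline{B''}]\cdot|E_W/B'| .$$
Since $g$ carries $B$-orbits bijectively to $B'$-orbits, the two indices are equal. Hence $\overline B=\overline{B'}=\theta\overline B$, and $\theta=\pm1$. $\square$

**Corollary 2.5.** *There is a $\Delta(\Gamma)$-invariant subspace $V'\subset V$ such that $A\cap V'$ preserves a model and the eigenvalues of every $\Delta(g)$ on $V/V'$ are roots of unity. In particular, if $BS(m,n)$ acts on $K$ and $|m|\ne|n|$, then $a$ preserves a model.*

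**Proof.** We use induction on $r$. If $A$ preserves a model, take $V'=V$. Otherwise let $V_1$ be the intersection of the hyperplanes in $\mathcal W$. Each $\Delta(g)$ has a positive power that preserves all $W\in\mathcal W$ and acts trivially on all $V/W$. This power acts trivially on $V/V_1$. The subgroup $A\cap V_1$ is commensurated and has smaller rank, so the induction hypothesis applies to it.

For $BS(m,n)$ take $A=\langle a\rangle$. Then $\Delta(t)=n/m\ne\pm1$, which forces $V'=V$. $\square$

### 2.3 Contracted elements fix most points

Keep $\Gamma$, $A$ and $V'$ as above. Put $B=A\cap V'$. This is a commensurated subgroup of $\Gamma$ and a direct summand of $A$. Fix a $B$-invariant model $Y$, and take $F_i,P_i,h_i$ from Lemma 2.2.

Let $\Omega\subset\bigsqcup_i\mathfrak X(F_i)$ be the set of points with finite $B$-orbit. It contains every $P_i$. It is $\Gamma$-invariant because $B$ is commensurated.

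Let $\mathcal G$ be the group of permutations $\sigma$ of $\Omega$ such that $|\sigma P_i\triangle P_i|=o(|P_i|)$. The permutations that move only $o(|P_i|)$ points of $P_i$ form a normal subgroup $\mathcal G_0$. Write $\sigma\approx\tau$ for equality modulo $\mathcal G_0$. By Lemma 2.2, $\Gamma$ acts on $\Omega$ through $\mathcal G$, and
$$\text{if $g\in\Gamma$ and $g\approx1$, then $g$ acts trivially on $K$.} \tag{2.4}$$

A subscript $\ell$ denotes the tensor product with $\mathbb Z_\ell$. Let $\widehat A=\prod_\ell A_\ell$ be the profinite completion, and use hats for closures in it. Put
$$\widetilde A=A+\widehat B\subset\widehat A .$$
Since $B$ has finite orbits on $\Omega$, its action extends continuously to $\widehat B$. This action preserves each $P_i$, and commutes with every element of $\Gamma$ that centralizes $B$. As $A\cap\widehat B=B$, we obtain a homomorphism $\widetilde A\to\mathcal G$, written $v\mapsto[v]$, which extends the action of $A$.

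For $g\in\Gamma$ and $v\in\widetilde A\cap\widehat{L(g)}$ we have $\Delta(g)v\in\widetilde A$ and
$$g\,[v]\,g^{-1}=[\Delta(g)v]. \tag{2.5}$$
To see this, note that the closure of $L(g)\cap B$ is open in $\widehat B$. So $v=u+w$, with $u\in A$ and $w$ in that closure. Then $u\in A\cap\widehat{L(g)}=L(g)$. The formula holds for $u$ by the definition of $\Delta$, and for $w$ by continuity.

**Lemma 2.6.** *Let $g\in\Gamma$ and $v\in B_\ell$. Suppose that $\Delta(g)^jv\in L(g)_\ell$ for all $j\ge0$, and that $\Delta(g)^jv\to0$ as $j\to\infty$. Then $[v]\approx1$.*

**Proof.** The vectors $\Delta(g)^jv$ span a $\Delta(g)$-stable submodule $M$ of $A_\ell\cap V'_\ell=B_\ell$. It is finitely generated and $\Delta(g)^j\to0$ on it. So $\Delta(g)^\kappa M\subset\ell M$ for some $\kappa\geq1$.

Every $B_\ell$-orbit in $P_i$ has cardinality $\ell^s$ with $s\le h_i$. Therefore $\ell^{h_i}B_\ell$ fixes $P_i$ pointwise. Put $j=\kappa h_i$. Then $[\Delta(g)^jv]$ fixes $P_i$ pointwise, and (2.5) gives
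$$[v]=g^{-j}\,[\Delta(g)^jv]\,g^j .$$
Hence $[v]$ fixes every point of $g^{-j}P_i$. By (2.2), it moves at most $\kappa h_i|P_i\setminus gP_i|$ points of $P_i$. This is $o(|P_i|)$ by Lemma 2.2(a). $\square$

## 3 Proofs of the main theorems

By Lemma 2.1, we may replace each birational action by an action on a finitely generated field $K$.

### 3.1 Baumslag–Solitar groups

**Proof of Theorem 1.** (i) If $|m|=|n|$, then $ta^dt^{-1}=a^{\pm d}$ and $J$ is trivial. Assume that $|m|\ne|n|$. We use Section 2.3 with $A=B=\langle a\rangle=\mathbb Z$. Here $\widetilde A=\widehat{\mathbb Z}$, $\Delta(t)=n/m$, $L(t)\supset m\mathbb Z$ and $L(t^{-1})\supset n\mathbb Z$.

Write $d=v+w$ in $\widehat{\mathbb Z}$, where $v$ has component $d$ at the finitely many primes $\ell$ with $\operatorname{ord}_\ell m\ne\operatorname{ord}_\ell n$, and component $0$ elsewhere.

If $\operatorname{ord}_\ell n>\operatorname{ord}_\ell m$, then $d\in m\mathbb Z_\ell$ and $n/m\in\ell\mathbb Z_\ell$. So Lemma 2.6 applies to the $\ell$-component of $v$, with $g=t$. If the inequality is reversed, it applies with $g=t^{-1}$. Hence $[v]\approx1$.

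At every other prime, $d$, $m$ and $n$ have the same valuation. Therefore $(n/m)^jw\in m\widehat{\mathbb Z}\cap n\widehat{\mathbb Z}$ for all $j\in\mathbb Z$. Repeated use of (2.5) gives
$$t^ka^dt^{-k}\approx t^k[w]t^{-k}=[(n/m)^kw].$$
The right side commutes with $a=[1]$. So $[t^ka^dt^{-k},a]\approx1$, and this commutator acts trivially by (2.4).

(ii) Let $\zeta$ be a primitive $d$-th root of unity. Choose a Möbius transformation $\mu$ of infinite order such that $y\mapsto\zeta y$ and $\mu$ generate the free product $(\mathbb Z/d)*\mathbb Z$. Define
$$a(x,y)=(x+1,\zeta y),\qquad t(x,y)=\left(\tfrac nm x,\ \mu(y)\right).$$
These maps satisfy the defining relation, so by (i) they give an action of $BS(m,n)/J$.

In this quotient the elements $c_k=t^ka^dt^{-k}$ commute with all $t^jat^{-j}$. They generate an abelian normal subgroup $N$, and satisfy $c_{k+1}^{m/d}=c_k^{n/d}$. Thus $N$ is a quotient of
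$$\mathbb Z[s^{\pm1}]\big/\left(\tfrac md s-\tfrac nd\right)\cong\mathbb Z\left[\tfrac nm,\tfrac mn\right],$$
where the isomorphism follows from Gauss's lemma. An element $u$ of this ring translates $x$ by $du$, so $N$ acts faithfully on $x$. It acts trivially on $y$, and the quotient by $N$ is $(\mathbb Z/d)*\mathbb Z$, which acts faithfully on $y$. Hence $BS(m,n)/J$ acts faithfully.

(iii) If $|m|=1$ or $|n|=1$, the normal closure of $a$ is abelian, so $J$ is trivial. We saw that $J$ is also trivial if $|m|=|n|$. In these cases (ii) gives an embedding.

Otherwise, after replacing $t$ by $t^{-1}$ if necessary, we have $|m|>|n|\ge2$. Then $m\nmid d$ and $n\nmid1$. By Britton's lemma the word $ta^dt^{-1}\,a\,ta^{-d}t^{-1}\,a^{-1}$ is nontrivial. It lies in $J$, so by (i) no birational action is faithful. $\square$

### 3.2 Commensurated abelian subgroups

We need the following standard fact, whose proof we include.

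**Lemma 3.1.** *A finitely generated subgroup of $GL_r(\mathbb Q_\ell)$ preserves a lattice if all eigenvalues of all its elements have absolute value one.*

**Proof.** Over a finite extension of $\mathbb Q_\ell$, put the group in block triangular form with absolutely irreducible diagonal blocks. In each block, Burnside's theorem gives group elements $g_j$ that form a basis of the matrix algebra. The entries of any $g$ in that block are fixed linear combinations of the traces of the $gg_j$ on the block, and these traces are bounded.

So we can choose bases in which the diagonal blocks are integral. Rescaling the successive bases makes the remaining entries of a finite symmetric generating set integral too. The group is therefore bounded, and it preserves the lattice spanned by the translates of $\mathbb Z_\ell^r$. $\square$

**Proof of Theorem 2.** We will find $N$ commuting with the whole centralizer of $A$ in $\Gamma$. This allows us to replace $A$ by a finite index subgroup and assume that $A\cong\mathbb Z^r$. We use the notation of Section 2.3. By (2.4), $\Gamma$ embeds in $\mathcal G/\mathcal G_0$.

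Let $S$ be a finite symmetric generating set of $\Gamma$, and let $L=\bigcap_{s\in S}L(s)$. For every prime $\ell$ we construct $\mathbb Z_\ell$-modules $C_\ell\subset B_\ell$ and $H_\ell\subset L_\ell$ such that:

1. $[v]\approx1$ for all $v\in C_\ell$;
2. $H_\ell+C_\ell$ is open in $A_\ell$;
3. $\Delta(s)H_\ell\subset H_\ell+C_\ell$ for all $s\in S$.

If $\ell\nmid[A:L]$, take $C_\ell=0$ and $H_\ell=A_\ell$.

Let $\ell$ be one of the finitely many other primes. For $g\in\Gamma$ put
$$U(g)=\{v\in V_\ell:\Delta(g)^jv\to0\text{ as }j\to\infty\},\qquad U=\sum_{g\in\Gamma}U(g).$$
The space $U(g)$ corresponds to the eigenvalues of $\Delta(g)$ of absolute value less than one. The sum $U$ is $\Delta(\Gamma)$-invariant. It lies in $V'_\ell$, because the eigenvalues on $V/V'$ are roots of unity.

The nonnegative powers of $\Delta(g)$ are bounded on $U(g)$. So Lemma 2.6 applies to every vector in a small enough lattice of $U(g)$. Finitely many of the $U(g)$ span $U$. Adding their lattices gives a lattice $C_\ell$ of $U$ which lies in $B_\ell$ and satisfies (1).

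On $V_\ell/U$, no $\Delta(g)$ has an eigenvalue of absolute value less than one. The same holds for $\Delta(g^{-1})$, so all eigenvalues have absolute value one. Lemma 3.1 gives an invariant lattice in $V_\ell/U$. Lift it to a lattice $H_\ell$ in a linear complement of $U$.

For $s\in S$ we have $\Delta(s)H_\ell\subset H_\ell+U$, and the components in $U$ are bounded. After multiplying $H_\ell$ by a large power of $\ell$, we get $H_\ell\subset L_\ell$ and (3). Property (2) holds by construction.

Put $H=\prod H_\ell\subset\widehat L$ and $C=\prod C_\ell\subset\widehat B$. Let $\mathcal N$ be the image of $H\cap\widetilde A$ in $\mathcal G/\mathcal G_0$. Only finitely many $C_\ell$ are nonzero, so $C$ has trivial image by (1). Since $C\subset\widetilde A$, the group $\mathcal N$ is also the image of $(H+C)\cap\widetilde A$.

By (2.5) and (3), $s\mathcal Ns^{-1}\subset\mathcal N$ for all $s\in S$. Hence $N=\Gamma\cap\mathcal N$ is an abelian normal subgroup of $\Gamma$. It contains $A\cap(H+C)$, which has finite index in $A$ because $H+C$ is open in $\widehat A$. Finally, the centralizer of $A$ commutes with the action of $\widetilde A$, and hence with $N$. $\square$

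A *generalized Baumslag–Solitar group of rank $r$* is the fundamental group of a finite graph of groups whose vertex and edge groups are all isomorphic to $\mathbb Z^r$.

**Corollary 3.2.** *For such a group $\Gamma$ the following are equivalent.*

*(a) $\Gamma$ has a faithful birational action.*

*(b) $\Gamma$ is virtually $\mathbb Z^r\rtimes F$ with $F$ free, or is an ascending HNN extension of $\mathbb Z^r$.*

*(c) $\Gamma$ is linear over $\mathbb Q$.*

**Proof.** Assume (a). We use standard facts about the action on the Bass–Serre tree [Serre80]. A vertex group $A$ is commensurated. Take $N$ from Theorem 2, and replace it by the normal closure of $N\cap A$. It is generated by commuting elliptic elements, so all its elements are elliptic. Hence it either fixes a vertex, or fixes no vertex and exactly one end.

In the first case $N\cong\mathbb Z^r$, and $\Gamma/N$ acts cocompactly with finite stabilizers on the fixed subtree of $N$. So $\Gamma/N$ is virtually free. The extension splits over a free subgroup of finite index.

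In the second case $\Gamma$ fixes the end. Signed translation toward that end defines a homomorphism $\Gamma\to\mathbb Z$. It is nonzero, since otherwise the finitely generated group $\Gamma$ would fix a vertex. Let $t$ map to the positive generator of the image, and let $v$ be a vertex on its axis. The kernel is the increasing union of the groups $t^k\Gamma_vt^{-k}$. So $\Gamma$ is an ascending HNN extension of $\Gamma_v$. This proves (b).

A group as in (b) virtually embeds in $\operatorname{Aff}(\mathbb Q^r)\times F$ for a finitely generated free group $F$. So (b) implies (c), and clearly (c) implies (a). $\square$

### 3.3 The Baumslag–Gersten group

**Proof of Theorem 3.** Since $bab^{-1}=a^2$, Corollary 2.5 gives an $a$-invariant model $Y$. Take $P=P_i$ and $h=h_i$ from Lemma 2.2. The whole group acts on $\mathfrak X(F_i)$, and $a$ permutes $P$. By Lemma 2.2(b), it suffices to show that $a$ moves only $o(|P|)$ points of $P$.

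The *$g$-period* of a point is the cardinality of its $\langle g\rangle$-orbit. For $j\ge1$, let $u_j$ be the number of points of $P$ whose $a$-period is greater than one and has its least prime factor in $(2^{j-1},2^j]$. Then $u_j=0$ for $j>h$.

We first bound $u_1$, the number of points of even $a$-period. The $a^2$-period of $bx$ equals the $a$-period of $x$. If this number is even, the $a$-period of $bx$ is twice as large. So if $x\in P$ has even $a$-period, then $b^hx$ has $a$-period greater than $|P|$ and lies outside $P$. By (2.2),
$$u_1\le h\,|P\setminus bP|. \tag{3.1}$$

Next let $o\subset P$ be an $a$-orbit whose cardinality has least prime factor $\ell\in(2^{j-1},2^j]$, with $j\ge2$. Choose a prime $\ell'$ dividing the order of $2$ modulo $\ell$. Since $\ell'$ divides the even number $\ell-1$, we have $\ell'\le2^{j-1}$.

Suppose that $y$ and $a^sy$ in $o$ both have finite $b$-period prime to $\ell'$. Then both are fixed by $b^M$ for some $M\geq1$ prime to $\ell'$, and
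$$a^sy=b^Ma^sy=a^{2^Ms}y .$$
So $\ell$ divides $(2^M-1)s$. It does not divide $2^M-1$, and hence it divides $s$. Thus all such points lie in one $\langle a^\ell\rangle$-orbit.

It follows that at least $(1-1/\ell)|o|$ points $y\in o$ have $b$-period infinite or divisible by $\ell'$. The $b$-period of $y$ equals the $a$-period of $t^{-1}y$. So for each of these points, either $y\notin tP$, or $t^{-1}y$ is counted by one of $u_1,\dots,u_{j-1}$. Since $y\mapsto t^{-1}y$ is injective, summing over orbits gives
$$\sum_{j=2}^k(1-2^{1-j})u_j\le|P\setminus tP|+\sum_{j=1}^{k-1}u_j\qquad(k\ge2). \tag{3.2}$$

Put
$$T_k=u_1+|P\setminus tP|+\sum_{j=2}^k2^{1-j}u_j .$$
Then (3.2) says that $u_k\le T_k$, and this also holds for $k=1$. Hence $T_k\le T_{k-1}+2^{1-k}T_k$ for $k\ge2$, and
$$u_k\le T_k\le T_1\prod_{j\ge1}(1-2^{-j})^{-1}\le4T_1 .$$
By (3.1), the number of points of $P$ moved by $a$ is at most
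$$4hT_1\le4h^2|P\setminus bP|+4h|P\setminus tP| .$$
This is $o(|P|)$ by Lemma 2.2(a). $\square$

## 4 Further remarks

### 4.1 Higman's group

Theorem 3 implies that every birational action of Higman's group
$$\langle x_j,\ j\in\mathbb Z/4\mid x_{j+1}x_jx_{j+1}^{-1}=x_j^2\rangle$$
is trivial. Indeed, let this group act on a finitely generated field $K$. Let $k_0$ be the algebraic closure of the prime field in $K$, which is a finite extension of the prime field. The group has no nontrivial finite quotient [Higman51], so it fixes $k_0$ pointwise.

Since $k_0$ is perfect, $K$ is the function field of a geometrically integral $k_0$-variety $X$. On $X^4$ let $a=(x_0,x_1,x_2,x_3)$ act factor by factor. Let $t$ be the cyclic shift for which $b=tat^{-1}=(x_1,x_2,x_3,x_0)$. Then $bab^{-1}=a^2$, so $a$ acts trivially by Theorem 3.

### 4.2 Remaining questions

The group $BS(2,3)$ is the standard example of a non-Hopfian group. Theorem 1 shows that it cannot supply a counterexample to the following statement, which we do not know how to prove.

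**Conjecture 4.1.** *Every finitely generated subgroup of $\operatorname{Bir}(X)$ is Hopfian.*

Our restrictions hold in every characteristic, but the examples in Theorem 1(ii) are in characteristic zero. This leaves the following case undecided.

**Question 4.2.** *Can $BS(1,n)$, with $|n|\ge2$, act faithfully by birational transformations in positive characteristic?*
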